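\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks, citecolor=blue]{hyperref}
\newcommand{\mld}{{\rm mld}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\Sing}{{\rm Sing}\,}
\newcommand{\codim}{{\rm codim}\,}
\newcommand{\ind}{{\rm ind}\,}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bH}{\mathbf{H}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Higher connectivity of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that minimal log discrepancies give a sharp lower bound for the connectivity of the smooth locus of the link of an arbitrary $\Q$-Gorenstein singularity. In particular, the link of an $n$-dimensional isolated singularity with minimal log discrepancy $a$ has $\pi_j=0$ for $j<\min\{2a-n+1,n\}$. We deduce a theorem of Barth--Larsen type for smooth loci of Fano varieties.
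\end{abstract}

\tableofcontents

\bigskip
\noindent{\bf MSC class}: 14J17, 14J45, 32S50.

\section{Introduction}

All varieties are defined over $\C$. Since Mumford's characterization of smooth surface points \cite{Mumford61}, one has asked how the algebraic invariants of a singularity $p\in X$ restrict its link $L(p\in X)$. Two kinds of answers are known.

The first assumes that there are few equations. The link of an $n$-dimensional isolated complete intersection is $(n-2)$-connected \cite{Milnor68,Hamm71}, and Grothendieck's theorems on purity and factoriality are the algebraic counterparts \cite{SGA2}.

The second assumes that the discrepancies are large. For a klt singularity, the fibers of a resolution are simply connected \cite{Kollar93,Takayama03}. Xu proved that the algebraic local fundamental group is finite \cite{Xu14}, and Braun proved the same for the topological fundamental group of the smooth locus of the link \cite{Braun21}, which settled Koll\'ar's conjecture. These theorems concern $\pi_1$.

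We show that discrepancies also control the higher homotopy groups. Let $X$ be a normal $\Q$-Gorenstein variety and $c\ge1$ an integer. Consider the following condition on all points $\eta$, closed or not, of $\Sing X$:
\begin{equation}\tag{$P_c$}
2\,\mld(\eta,X)>\codim\eta+c-1\qquad\text{and}\qquad \codim\eta\ge c+1.
\end{equation}

\begin{thm}\label{t-local}
If $X$ satisfies $(P_c)$, then the smooth locus of $L(p\in X)$ is $c$-connected for every singular point $p\in X$.
\end{thm}

The singularity need not be isolated, and we assume nothing about its equations or its symmetries. For isolated singularities the statement reads as follows.

\begin{cor}\label{c-isolated}
Let $p\in X$ be an $n$-dimensional isolated $\Q$-Gorenstein singularity with minimal log discrepancy $a$. Then
$$\pi_j(L(p\in X))=0\qquad\text{for } 1\le j<\min\{2a-n+1,\,n\}.$$
\end{cor}

So the conclusion of Milnor and Hamm holds as soon as $a>n-\frac32$. Theorem \ref{t-local} is sharp for every $c$. Indeed, the ordinary double point of dimension $c+2$ satisfies $(P_c)$, it misses $(P_{c+1})$ only because the first inequality becomes an equality, and its link has $\pi_{c+1}\ne0$. The theorem is also sharp far from complete intersections. The cones over the quadratic Veronese varieties, $\PP^r\times\PP^r$, ${\rm Gr}(2,r)$ and the Cayley plane have $2a-n=0,1,3,7$, and the first homotopy groups of their links occur in degrees $1,2,4,8$.

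We obtain a version of Grothendieck's theorems in which discrepancies replace the number of equations.

\begin{cor}\label{c-purity}
If $X$ satisfies $(P_c)$, then $H^j(X,\Z)\to H^j(X_\reg,\Z)$ is bijective for $j\le c$ and injective for $j=c+1$. If $c\ge2$, the analytic local rings of $X$ are factorial.
\end{cor}

There is also a global statement. It is an analog of the Barth--Larsen theorem \cite{Larsen73}, and it extends to higher degrees Wi\'sniewski's theorem that a Fano manifold of dimension $n$ and index greater than $\frac n2+1$ has Picard number one \cite{Wis90}.

\begin{thm}\label{t-global}
Let $V$ be a Fano variety of dimension $n$ satisfying $(P_c)$, where $2\le c\le n$. Assume that $-K_V\sim_\Q aH$ for an ample Cartier divisor $H$, and that $2a>n+c$. Then $\pi_2(V_\reg)=\Z$, and $\pi_j(V_\reg)=0$ for all other $j\le c$.
\end{thm}

Discrepancies have been related to links before, through the indices of Reeb orbits \cite{McLean16}, and to the dimensions of spaces of arcs \cite{EMY03,Landi26}. We know of no earlier result in which they bound the higher homotopy groups of a general singularity.

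The proof studies holomorphic discs in $X$ and has two parts. In the first we show that the ways to move a disc off $\Sing X$ form a highly acyclic space (Proposition \ref{p-smoothings}). The reason is that, among maps from a nodal curve, those which send the node to $\Sing X$ have codimension at least $c$. A Lefschetz theorem then extends cohomology classes from nodal curves to annuli, where a monodromy exchanges the two branches. It follows that low degree classes on the link extend to the space of all discs not contained in $\Sing X$. In the second part we show that every cycle on the link of a klt singularity bounds in that space. This comes from the acyclicity of the space of rational curves on the fiber of a resolution (Proposition \ref{p-fiber}), which we prove by a local-to-global induction with Koll\'ar components, in the spirit of \cite{Xu14}.

Several tools are borrowed. Lemma \ref{l-model} is an analytic form of the theorem of Drinfeld, Grinberg and Kazhdan \cite{Drinfeld02}, and gluing by sprays is a standard method of Oka theory \cite{Forstneric17}. The use of the minimal model program in Proposition \ref{p-fiber} is modeled on \cite{dFKX17,GNT19}. Proposition \ref{p-rc} is a version for rationally connected varieties of Gaitsgory's contractibility theorem \cite{Gaitsgory13}. It is close to the approximation and stability results in \cite{Gournay12,DGX26,HW26,Stab26}. We prove it in full, but claim no priority for it. The only recent preprint that our proofs use is Zheng Xu's, for the theorem that \emph{every klt Fano variety has a free rational curve in its smooth locus} (\cite[Theorem 1.1]{ZXu26}; see also \cite[Corollary 6.2]{CT26}).

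\section{Higher connectivity of klt singularities}

\noindent{\bf Notation and Convention:} Our terminology is that of \cite{KM98}. The number $\mld(\eta,X)$ is the minimal log discrepancy of a divisor with center $\overline\eta$. Condition $(P_c)$ gives $\mld(\eta,X)>c$ on $\Sing X$, so $X$ is terminal. A projective morphism $V\to W$ is of \emph{Fano type} if $-(K_V+B)$ is relatively ample for some klt pair $(V,B)$. A \emph{contraction} is a projective surjection with connected fibers. Homology and cohomology have coefficients in an arbitrary field $\Lambda$ unless we say otherwise. We write $X_\epsilon$ for the intersection of $X$ with a small ball around $p$, and $U=X_\epsilon\cap X_\reg$. If $p$ is singular, $U$ retracts to the smooth locus of the link.

\vspace{4mm}
Everything follows from the next statement.

\begin{prop}\label{p-main}
If $X$ satisfies $(P_c)$, then $H^k(U,\Lambda)=0$ for $1\le k\le c$.
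\end{prop}

\begin{proof}[Proofs of the results in the introduction]
By \cite{Braun21}, $\pi_1(U)$ is finite. If it is nontrivial, take the cover of $U$ given by a subgroup of prime order $\ell$. By the Riemann existence theorem, it extends to a finite cover $p'\in X'$ of an \'etale neighborhood of $p$, which is \'etale over $X_\reg$. Log discrepancies do not decrease under this cover \cite[5.20]{KM98}, so $X'$ satisfies $(P_c)$. But the smooth locus of a small neighborhood of $p'$ has fundamental group $\Z/\ell$, contrary to Proposition \ref{p-main} with $\Lambda=\mathbb F_\ell$. So $U$ is simply connected, and Theorem \ref{t-local} follows from Proposition \ref{p-main} and the Hurewicz theorem. Corollary \ref{c-isolated} is a special case.

The first part of Corollary \ref{c-purity} follows from the Leray spectral sequence of $X_\reg\subset X$. If $c\ge2$, then $H^1(U,\OO)=0$, because $X$ is Cohen--Macaulay and $\Sing X$ has codimension at least three. Hence ${\rm Pic}(U)\subset H^2(U,\Z)=0$.

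In Theorem \ref{t-global}, the cone over $(V,H)$ has dimension $n+1$ and minimal log discrepancy $a$ at its vertex. Elsewhere it is a $\C^*$-bundle over $V$. So the cone satisfies $(P_c)$, and the circle bundle of $H$ over $V_\reg$ is $c$-connected. We conclude by its homotopy exact sequence.
\end{proof}

From now on $X\subset\C^M$ is affine of dimension $n$ and satisfies $(P_c)$, and $\OO(mK_X)$ has a generator $\omega$. Fix a projective resolution $\pi:Y\to X$ which factors through a small $\Q$-factorialization and is an isomorphism over $X_\reg$, such that $E=\pi^{-1}(\Sing X)=\sum E_j$ is a simple normal crossing divisor. The log discrepancy $A_j$ of $E_j$ is greater than $c$.

\subsection*{Discs and annuli}

Functions on a compact bordered curve $C$ are holomorphic in the interior and of Sobolev class $H^1$ on the boundary. They form a Banach algebra $\OO(C)$ which is a Hilbert space. Let $\M(C)$ be the space of maps $f:C\to X$ with $f(\partial C)\subset X_\reg$. A \emph{contact} of $f$ is a point of the finite set $f^{-1}(\Sing X)$. We use the closed unit disc $D$ and, for small $s$, the curves
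$$C_s=\{xy=s,\ |x|\le1,\ |y|\le1\}.$$
Writing functions as $f_1(x)+f_2(y)$ identifies all the spaces $\OO(C_s)$. Let $\A$ be the space of pairs $(s,f)$ with $f\in\M(C_s)$. A superscript $\circ$ denotes the open set of maps without contacts.

Given vector fields $v_1,\dots,v_r$ and small functions $a=(a_1,\dots,a_r)$ on $C$, we let $e(a,f)$ be the map whose value at $t$ is the image of $f(t)$ under the time one flow of $\sum a_i(t)v_i$.

\begin{lem}\label{l-model}
Let $f$ be a point of $\M(D)$ or $\A$.
\begin{enumerate}
\item A neighborhood of $f$ is a product $N\times\BB$ of a finite dimensional analytic space and a Hilbert ball. The function $s$ and the set of contacts depend only on the first factor.
\item Assume that no contact of $f$ is a node, and enclose the contacts in disjoint discs $D_i$. Let $N_i$ be the space given by (1) for $f|_{D_i}$. Then near $f$, the restriction map to $\prod N_i$ is a topologically trivial fibration whose fiber is a ball.
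\end{enumerate}
\end{lem}

\begin{proof}
Choose polynomial vector fields $v_i$ on $\C^M$ which are tangent to $X$ and span $T_{X_\reg}$. We take them to vanish along $\Sing X$ to such an order that they lift to fields on $Y$ vanishing along $E$. Choose a general linear projection $\rho:\C^M\to\C^n$ and $M-n$ general equations of $X$, so that their Jacobian along $\ker\rho$ has no zero on $f(\partial C)$. Multiplication by a function without zeros on $\partial C$ is a Fredholm operator. So the linearization of these equations at $f$ has finite dimensional cokernel, and its kernel contains $\{\sum a_iv_i(f)\}$ as a closed subspace of finite codimension.

Let $\BB$ be a small ball in a closed subspace of $\OO(C)^r$ which maps isomorphically onto $\{\sum a_iv_i(f)\}$, and let $F$ be a complement to the latter in $\OO(C)^M$. Then
$$(s,h,a)\mapsto(s,e(a,f+h)),\qquad h\in F,\ a\in\BB,$$
is a local isomorphism of the ambient spaces. The flows preserve $X$ and $\Sing X$. Let $N$ be the set of $(s,h)$ such that $f+h$ maps to $X$. The chosen equations are Fredholm on $F$, so $N$ is an analytic subset of a finite dimensional manifold. This proves (1).

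For (2), let $C'$ be the complement of slightly smaller discs. As bordered curves are Stein, the maps $C'\to X_\reg$ form a Hilbert manifold, submersive over the parameter $s$. A map near $f$ consists of such a map and of points $(n_i,a_i)\in N_i\times\BB_i$ which agree with it on the annuli $C'\cap D_i$. The linearization of these matching equations, with the $n_i$ fixed, is surjective. This is Cartan's theorem B for the sheaf generated by the $v_i(f)$. Now apply the implicit function theorem with the $n_i$ as parameters.
\end{proof}

Let $\HH^j$ be the sheaf on $\M(D)$ or $\A$ associated with $V\mapsto H^j(V^\circ)$. Lemma \ref{l-model}(2) and the K\"unneth formula give
\begin{equation}\label{e-product}
\HH^*_f=\bigotimes_i\HH^*_{f|D_i}.
\end{equation}
By an \emph{arc} we mean a germ $\gamma:(\C,0)\to X$ which is not contained in $\Sing X$. By (\ref{e-product}), $\HH^*_\gamma$ does not depend on the small disc on which we represent $\gamma$. We say that $\gamma$ is \emph{smoothable} if $\HH^0_\gamma\ne0$. A map as in Lemma \ref{l-model}(2) is a limit of maps without contacts if and only if the arcs at its contacts are all smoothable.

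\begin{lem}\label{l-dim}
Let $N$ be the space given by Lemma \ref{l-model} at a point of $\A$ with $s=0$, and let $N_0=\{s=0\}\subset N$. There is an integer $d$ such that $s$ is a submersion of relative dimension $d$ on the manifold $N^\circ$, and $\dim(N_0\setminus N_0^\circ)\le d-c$.
\end{lem}

\begin{proof}
For a space $\Theta$ of first order deformations of $f\in N_0$, let $\ind\Theta$ be the Fredholm index of $d\rho:\Theta\to\OO(C_0)^n$. The index $\iota$ of the tangent space of $\BB$ is constant. A submanifold of $N_0$ has dimension $\ind\Theta-\iota$, where $\Theta$ is the tangent space of its product with $\BB$.

Write $\rho^*(dz_1\wedge\dots\wedge dz_n)^m=J\omega$. The number $mw$ of zeros of $J\circ f$ on the two branches of $C_0$ is constant. If $f$ has no contacts, the space of all its deformations has index $-w$. So we put $d=-w-\iota$.

Stratify $E$ and $\Sing X$ by smooth subvarieties, refining the stratification of $E$ by the $E_j$, so that each stratum of $E$ maps submersively to a stratum of $\Sing X$. Let $f$ be a general point of a component of $N_0\setminus N_0^\circ$. Near $f$, the maps in this component lift to $Y$ on each branch, in a holomorphic family. Their contacts move holomorphically, stay in fixed strata, and have constant intersection multiplicities $m_j$ with the $E_j$. For each contact put $A=\sum m_jA_j>c$.

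The determinant of $T_Y(-\log E)\to(\rho\pi)^*T_{\C^n}$ vanishes along $\frac1m\pi^*{\rm div}(J)+\sum A_jE_j$. Hence the sections of $T_Y(-\log E)$ on the two branches map to $\OO(D)^n\oplus\OO(D)^n$ with index $-w-\sum A$. The subspace $\OO(C_0)^n$ has codimension $n$ there. Tangent vectors to our family are such sections, except that a contact other than the node may move, which adds at most one dimension. So each of those contacts lowers the index by at least $A-1>c-1$.

If the node is not a contact, matching at the node imposes $n$ conditions, and there is at least one other contact. Thus $\ind\Theta<-w-(c-1)$.

Otherwise the node maps to a stratum of $\Sing X$ with generic point $\eta$. Its two preimages have numbers $A',A''$. They map to strata which have codimensions $k',k''$ in the intersections of the $E_j$ containing them. Monomial valuations at the generic points of these strata show that $A'+k'$ and $A''+k''$ are at least $\mld(\eta,X)$. Tangency to the strata imposes $k'+k''$ conditions, and matching imposes $\dim\overline\eta$ more. Therefore
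$$\ind\Theta\le-w-2\,\mld(\eta,X)-\dim\overline\eta+n<-w-(c-1).$$
In both cases the component has dimension at most $d-c$.
\end{proof}

\begin{lem}\label{l-smooth}
Every arc is smoothable.
\end{lem}

\begin{proof}
We first show that $\gamma$ is smoothable if $\gamma(t^r)$ is, for some $r\ge2$. After rescaling, $\gamma$ is defined on a large disc on which $0$ is its only contact. For $s=(-\sigma)^r$, consider the function $\varphi_\sigma=(x-\sigma)^r/x$ on $C_s$. It tends to $\varphi_0=x^{r-1}+y$ as $\sigma\to0$. For $\sigma\neq0$, the only contact of $\gamma\circ\varphi_\sigma$ is a copy of $\gamma(t^r)$. So $\gamma\circ\varphi_0$ is in the closure of $N^\circ\cap\{s\ne0\}$. This closure meets $N_0$ in pure dimension $d$. By Lemma \ref{l-dim}, $\gamma\circ\varphi_0$ is then in the closure of $N_0^\circ$. Its restriction to the second branch is $\gamma$, so $\gamma$ is smoothable.

A general deformation of the lift of an arc to $Y$ meets $E$ transversally at general points. So it suffices to treat an arc $\gamma$ which is transversal to a component $S$ of $E$ at a general point. Run a $(K_Y+E)$-MMP with scaling over $X$. It is also an MMP for the klt boundary $E-\epsilon\sum A_jE_j$, so it terminates by \cite{BCHM10}, and it contracts all components of $E$. Let $Y_i\to Y_{i+1}$ be the step which contracts $S$. By descending induction, we may assume the result for the components contracted later.

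The pair $(Y_i,S)$ is plt, and $-S$ and $-(K_{Y_i}+S)$ are ample and proportional over $Y_{i+1}$. Let $\mathcal Y\to Y_i$ be the stack of local index one covers of $S$, and let $\mathcal S\subset\mathcal Y$ be the Cartier divisor over $S$. Let $\mathcal F\subset\mathcal S$ be a general fiber of the contraction, and $L=\OO(-\mathcal S)|_{\mathcal F}$. By adjunction $\mathcal F$ is klt and $-K_{\mathcal F}$ is a positive rational multiple of $L$. Hence the projective cone over $(\mathcal F,L)$ is a klt Fano variety. By \cite{ZXu26} it has a free rational curve in its smooth locus. A general such curve misses the vertex. The natural stack structure of the cone is trivial in codimension one, so by purity it is trivial on the smooth locus. The curve therefore projects to a nonconstant free curve $\psi:\PP^1\to\mathcal F_\reg$. The stacks $\mathcal S$ and $\mathcal Y$ are smooth along $\psi$, and $\psi^*T_{\mathcal Y}(-\log\mathcal S)$ is nef. Put $r=\deg\psi^*L>0$.

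We may assume that $\psi(\infty)$ is the center of $\gamma$. Choose coordinates $(z,\tau)$ there with $S=\{\tau=0\}$ and $\gamma(t)=(0,t)$. Let $w$ be the coordinate on $\PP^1$. The normal bundle of $\mathcal S$ has a section along $\psi$ with no zeros, whose only pole is at $\infty$ and has leading term $w^r$. Let $\mathcal Y_\sigma$ be the deformation of $\mathcal Y$ to this normal bundle. For large $R$, glue $\{|w|<2R\}\times(\mathcal Y_\sigma\setminus\mathcal S)$ to the chart over $\{R<|w|\le\infty\}$ with fiber coordinates $(z,\tau/\sigma w^r)$. Near the graph of our section, this gives a holomorphic family of manifolds over $\PP^1$. For $\sigma=0$ the graph is a compact curve with normal bundle $\psi^*T_{\mathcal Y}(-\log\mathcal S)$. By Kodaira's stability theorem it deforms to all small $\sigma$.

We obtain maps from $\{|w|\le\epsilon|\sigma|^{-1/r}\}$ to the smooth locus of $Y_i\setminus S$. In the coordinate $t=\sigma^{1/r}w$, their images in $X$ converge to $\gamma(t^r)$. After a small perturbation, their contacts are transversal intersections with the remaining components of $E$ at general points. These are smoothable by induction. Hence so is $\gamma(t^r)$, and so is $\gamma$.
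\end{proof}

\begin{prop}\label{p-smoothings}
For every arc $\gamma$, we have $\HH^j_\gamma=H^j({\rm point})$ for $j\le c-2$.
\end{prop}

\begin{proof}
Again let $\gamma$ be defined on a large disc with its only contact at $0$. Apply Lemma \ref{l-dim} at the point $f_0=\gamma(x+y)$, $s=0$, of $\A$. Let $\mathcal G$ be the restriction to $N_0$ of the derived direct image of $\Lambda_{N^\circ}$. Direct image under an open embedding is left exact for the perverse $t$-structure, and restriction to a principal divisor has perverse amplitude $[-1,0]$ (cf.\ \cite[Section 10.3]{KS90}). So $\mathcal G[d]$ lies in ${}^pD^{\ge0}$. Its local cohomology along $N_0\setminus N_0^\circ$, which has dimension at most $d-c$, therefore vanishes in degrees less than $c$. Thus, for a small representative of $N$,
$$H^j(N^\circ)\to H^j(N_0^\circ)\quad\text{is surjective for } j\le c-2.$$

Let $\beta\in\HH^j_\gamma$ with $j\le c-2$. Pull it back to $N_0^\circ$ by restricting maps to the first branch, and extend it to $N^\circ$. This gives a section $\tilde\beta$ of $\HH^j$ near $f_0$.

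Fix a small $\kappa\neq0$ and consider the maps $f_s=\gamma(x+y+\kappa)$ on $C_s$. Their contacts are given by $x^2+\kappa x+s=0$, and for $s=0$ there is one on each branch. Let $s$ run through a loop which starts at $0$ and goes once around $\kappa^2/4$. The two contacts stay distinct, and they are exchanged at the end. The function $x+y+\kappa$ identifies the arc at each of them with $\gamma$. So (\ref{e-product}) identifies the pullback of $\HH^*$ to this path with the constant sheaf $\HH^*_\gamma\otimes\HH^*_\gamma$, and the monodromy exchanges the factors.

In the same way $\HH^*$ is constant along the path from $\gamma(t)$ to $\gamma(t+\kappa)$ in $\M(D)$. So the value of $\tilde\beta$ at the base point of the loop is $\beta\otimes1$. As $\tilde\beta$ is invariant under monodromy, $\beta\otimes1=1\otimes\beta$. By Lemma \ref{l-smooth}, $1\neq0$ in $\HH^0_\gamma$. Hence $\beta$ is a constant if $j=0$, and it is zero if $j>0$.
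\end{proof}

Let $T$ be the space of all maps $D\to X_\epsilon$ whose image is not contained in $\Sing X$. It contains $U$ as the set of constant maps.

\begin{lem}\label{l-extend}
The restriction $H^k(T)\to H^k(U)$ is surjective for $k\le c$.
\end{lem}

\begin{proof}
Let $\Delta$ be the interior of $D$, and let $\Sigma\subset T\times\Delta$ be the set of $(f,t)$ with $f(t)\in\Sing X$. Evaluation pulls a class on $U$ back to the complement of $\Sigma$. It is enough to extend it to $T\times\Delta$. So we must show that the local cohomology sheaves of $\Lambda$ along $\Sigma$ vanish in degrees at most $c+1$.

First let $f\in\M(D)$. We may replace $T$ by the space $N$ of Lemma \ref{l-model}. Put $Z=N\setminus N^\circ$. By (\ref{e-product}), Lemma \ref{l-smooth} and Proposition \ref{p-smoothings}, the local cohomology complex $\mathcal K$ of $\Lambda_N$ along $Z$ lies in degrees at least $c$. The local cohomology of $\Lambda_{N\times\Delta}$ along $\Sigma$ is $g^!\mathcal K[-2]$, where $g:\Sigma\to Z$ is the projection. Since $g$ is finite, $g^!$ is left exact, and the claim follows.

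For arbitrary $f\in T$, choose $\lambda<1$ close to $1$ such that $f(\lambda\,\cdot)\in\M(D)$. The homotopy $(f',t)\mapsto(f'(\mu\,\cdot),t/\mu)$, $\lambda\le\mu\le1$, is small near $f$, and it preserves $\Sigma$ and its complement. It reduces the vanishing at $(f,t)$ to the case just treated.
\end{proof}

\subsection*{Spaces of rational curves}

Condition $(P_c)$ plays no role in this part. Let $Z$ be a projective variety, possibly reducible, with affine cone $\hat Z$. Let $P_d(Z)$ be the space of nonzero polynomial maps $\C\to\hat Z$ of degree at most $d$, and $P(Z)=\varinjlim P_d(Z)$. Let $Q_d(Z)$ be the set of morphisms $\PP^1\to Z$ of degree at most $d$, with the quotient topology from $P_d(Z)/\C^*$. This is the topology of convergence in measure. The space $Q_d(Z)$ is the quotient of a projective variety by a closed algebraic equivalence relation, so it is compact and semialgebraic \cite{Brumfiel87}. Put
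$$\bH(Z)=\varinjlim H_*(Q_d(Z)),$$
and define $\bH(Z,Z')$ in the same way for a closed subset $Z'$. These groups are functorial and independent of the embedding. The fibers of the unit sphere of $P_{d+e}(Z)$ over $Q_d(Z)$ are spheres of dimension greater than $2e$. Hence $\bH(Z)=H_*(P(Z))$. We call $Z$ \emph{null} if $\bH(Z)=\bH({\rm point})$.

\begin{prop}\label{p-rc}
A smooth projective rationally connected variety $R$ is null.
\end{prop}

\begin{proof}
By translating and rescaling the variable we see that $P(R)$ is connected. We show that $\pi_k(P(R))=0$ for $k\ge1$. The idea is to realize a family of loops along a cycle of an elliptic curve, and then to move that cycle to a vanishing cycle. Write $\hat R^\circ=\hat R\setminus0$ and $\nu=\dim\hat R$, and fix $q\in\hat R^\circ$.

\emph{Step 1: germs.} Let $G$ be the space of nonzero germs $(\C,0)\to\hat R$. A compact family in $G$ is understood to be defined on a common disc. We claim that a sphere in $P(R)$ which bounds a ball in $G$ also bounds one in $P(R)$. Let $d$ bound the degrees on the sphere and the vanishing orders on the ball. Take $l$-jets $(u_0,\dots,u_l)$ with $l\gg d$, normalized by $\sum_{i\le d}|u_i|^2=1$. Among these jets, those with $u_i=0$ for all $i>d$ form the unit sphere of $P_d(R)$, which is a neighborhood retract. The normalized flow $u(t)\mapsto u(\lambda t)$ preserves this subset. As $\lambda\to0$, it moves any compact set into any neighborhood of it. This proves the claim.

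A compact family of nonzero function germs is joined linearly to $t^l$, for $l\gg0$, through nonzero germs. The same holds for nonconstant germs. So the homotopy class of a family in $G$ does not change if we multiply it by nonzero functions, or compose it with nonconstant germs fixing $0$. For a family of polynomials, the latter germs need not fix $0$.

\emph{Step 2: sprays.} Very free curves pass through every point of $R$ in a general direction, and they move with the point \cite[IV.3.9]{Kollar96}. Lift them to the cone, and add the scaling $(g,\zeta)\mapsto(1+\zeta)g$. Near each point of $\hat R^\circ$ we get holomorphic maps $S_1(g,\zeta),\dots,S_\nu(g,\zeta)$ to $\hat R$, polynomial in $\zeta$, such that $S_l(g,0)=g$ and the vectors $\partial_\zeta S_l(g,0)$ form a basis of the tangent space. For $g,g'$ in a small ball $O$, there are unique small $\lambda_l$ with
\begin{equation}\label{e-chain}
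g_0=g,\qquad g_l=S_l(g_{l-1},\lambda_l),\qquad g_\nu=g'.
\end{equation}
They are holomorphic in $(g,g')$ and vanish for $g=g'$.

We now define $e(a,\cdot)$ by homogeneous vector fields $v_1,\dots,v_r$ on $\hat R$ which vanish at $0$ and span the tangent bundle of $\hat R^\circ$. We take $O$ so small that $\nu$ of them form a frame near $O$, and that an equation $e(a,g)=g'$ between points near $O$ determines the frame components of $a$ from the other components.

\emph{Step 3: an approximate map.} Let $B=S^{k-1}$. Represent an element of $\pi_k(P(R))$ by loops $u_{b,\theta}\in P_d(R)$, $b\in B$, $\theta\in[0,1]$, with $u_{b,0}=u_{b,1}=q$. Subdivide $[0,1]$ finely and use partitions of unity on $B$. This gives continuous functions
$$0=\theta_0\le\theta_1\le\dots\le\theta_J=1$$
on $B$, distinct points $z_j\in\C$, and balls $O_j$ as in Step 2, with the following property. If $b$ lies in the closure $B_j$ of $\{\theta_{j-1}<\theta_j\}$, then $u_{b,\theta}(z_j)\in O_j$ for $\theta_{j-1}(b)\le\theta\le\theta_j(b)$. We may assume $J\ge2$.

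Choose $0<r_1\ll\dots\ll r_J$ and put
$$\Phi(w)=z_1+\sum_{j<J}(z_{j+1}-z_j)\frac{w}{w+\sqrt{r_jr_{j+1}}}.$$
On the annulus $\Omega_j=\{r_j\le|w|\le2r_j\}$ the function $\Phi$ is as close to $z_j$ as we like. Let $C=\C^*/s^\Z$, where $s>0$ is small and very general. Cover $C$ cyclically by closed concentric annuli, called pieces, with thin overlaps, and define a map on each piece as follows.
\begin{enumerate}
\item On a piece reaching from $\Omega_j$ to $\Omega_{j+1}$, use $f_j=u_{b,\theta_j(b)}\circ\Phi$. There are also two end pieces, with $f_0=f_J=q$.
\item Inside $\Omega_j$ there are $\nu$ pieces. For $b\in B_j$, define functions $g_l$ and $\lambda_l$ on $\Omega_j$ by (\ref{e-chain}) with $g=f_{j-1}$ and $g'=f_j$. On the $l$-th piece, whose middle radius we call $\varrho$, use
$$S_l(g_{l-1},\lambda_l\chi_N),\qquad\chi_N=\frac{w^N}{\varrho^N+w^N}.$$
For $b\notin B_j$ use $f_{j-1}=f_j$, which we regard as the case $\lambda_l=0$.
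\item On a closing piece, which joins the two end pieces, use the constant $q$.
\end{enumerate}
For fixed $N$ these maps are meromorphic, with poles bounded by a fixed divisor, and continuous in $b$. Their differences on the overlaps tend to zero as $N\to\infty$.

\emph{Step 4: gluing.} On the pieces of the first two kinds, replace $f_j$ by $e(a,f_j)$ and $g_{l-1}$ by $e(a,g_{l-1})$. Here $a$ is an unknown small $\C^r$-valued function on the piece, which vanishes to high order at the poles of $\Phi$. By homogeneity the flows are defined and do not increase the poles.

On an overlap in $\Omega_j$, with $b\in B_j$, we require the two maps to agree, and also the components of $a$ outside the frame. This is an equation $a^+=\Psi_N(b,w,a^-)$. If all $\lambda_l$ vanish, it reads $a^+=a^-$, and we impose this equation when $b\notin B_j$. So $\Psi_N$ is continuous in $b$ and holomorphic in the other variables. It converges uniformly to a map $\Psi_\infty$, which fixes $a=0$ and has invertible derivative there.

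On the closing piece choose points $w_i$ off the real axis, and indices $l(i)$. Away from small discs around the $w_i$, the unknown is a holomorphic map close to $q$. On the disc around $w_i$ it is $S_{l(i)}(y_i,\varepsilon_i/(w-w_i))$, where $y_i$ is holomorphic and close to $q$, and $\varepsilon_i\in\C$ is small. We require agreement on all the remaining overlaps.

For $N=\infty$ this system has the trivial solution. We claim that its linearization there is surjective for all $b$, if the $w_i$ and $l(i)$ are well chosen. The derivatives of $\Psi_\infty$, and the identity on the remaining overlaps, define a vector bundle $\mathcal V_b$ of rank $r$ on $C$. Without the unknowns $\varepsilon_i$, the cokernel is a quotient of $H^1(C,\mathcal V_b)$. By Serre duality, this finite dimensional space is spanned by the classes of simple poles at points of the closing piece. The image of such a class in the cokernel depends only on the image of its residue in $T_q\hat R$. The unknown $\varepsilon_i$ contributes the pole at $w_i$ with residue $\partial_\zeta S_{l(i)}(q,0)$. So finitely many $w_i$ suffice for one $b$. Surjectivity is an open condition, so finitely many distinct $w_i$ suffice for all $b$.

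The implicit function theorem now gives, for large $N$, a small solution which is continuous in $b$. We obtain a continuous family of nonzero meromorphic maps $h_b:C\dashrightarrow\hat R$, with poles bounded by a fixed divisor.

Let $\delta\subset C$ be the image of the positive real axis. Taking germs along $\delta$ gives a map $B\times\delta\to G$. We claim that it is homotopic to $(b,\theta)\mapsto u_{b,\theta}$. Let $\theta(b,w)$ increase from $\theta_{j-1}(b)$ to $\theta_j(b)$ as $w$ crosses $\Omega_j$, and be locally constant in $w$ elsewhere. On $\delta$ we have $0\le\chi_N\le1$. So for $w\in\delta$ and small $t$ we can write
$$h_b(w+t)=e\big(a,\,u_{b,\theta(b,w)}(\Phi(w+t))\big)$$
with $a=a(b,w,t)$ continuous, and holomorphic in $t$. Indeed, we use the solution just found, except on $B_j\times\Omega_j$ and on the closing piece. There we keep (or interpolate) the components outside the frame and solve for the frame components. Now scale $a$ to zero, and deform $\Phi(w+t)$ to $t$ as in Step 1. This proves the claim.

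\emph{Step 5: monodromy.} Multiplying by a fixed elliptic function, we may assume that $h_b$ has its only pole at the origin of $C$, chosen off $\delta$, and that the order of this pole is at most some $d'$. Consider the curves $C(\tau):y^2=x^3+x^2+\tau$. Let $\Gamma_{d'}(\tau)$ be the unit sphere in the cone of maps $C(\tau)\dashrightarrow\hat R$ with such a pole. These spaces form a proper family, which is topologically locally trivial outside a finite set of $\tau$ \cite{Verdier76}. Since $s$ is very general, $C=C(\tau)$ for a value $\tau$ which avoids these finite sets for all $d'$.

The monodromy group of the curves $C(\tau)$ is ${\rm SL}_2(\Z)$. So there is a path from $\tau$ to $0$, otherwise avoiding the finite set, which carries $\delta$ to the vanishing cycle of the nodal curve $C(0)$. Transport the family $h_b$ along this path. Near its end, the family of the $\Gamma_{d'}$ retracts to $\Gamma_{d'}(0)$, so we can continue the homotopy to $\tau=0$. Represent the vanishing cycle by a small circle around the node on one branch of $C(0)$. Since $C(0)$ is irreducible, the limit maps have nonzero germs at all points of the disc bounded by this circle.

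Hence $B\times\delta\to G$ extends to $B\times D$. In other words, our family of based loops is trivial in the free loop space of $G$. It follows that the given class is zero in $\pi_k(G)$. By Step 1 it is zero in $\pi_k(P(R))$.
\end{proof}

We call a morphism $f:V\to W$ of projective varieties an \emph{equivalence} if $\bH(f^{-1}Z)\to\bH(Z)$ is bijective for every closed $Z\subset W$.

\begin{lem}\label{l-formal}
Let $f:V\to W$ be a morphism of projective varieties.
\begin{enumerate}
\item If $f$ is an isomorphism over $W\setminus Z$, then $\bH(V,f^{-1}Z)=\bH(W,Z)$.
\item Assume that the fibers of $f$ are null. Assume also that for every rational curve $C\subset W$, the morphism $f^{-1}C\to C$ coincides over an open set with a morphism $S\to\PP^1$ whose source and fibers are null. Then $f$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Choose embeddings such that $f$ does not increase degrees. In (1), $f$ gives closed embeddings
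$$Q_d(V)\setminus Q_d(f^{-1}Z)\subset Q_d(W)\setminus Q_d(Z).$$
The curves in the right hand side form a family of finite type, so their lifts have bounded degree. Thus the two direct systems are interleaved, and they have the same Borel--Moore homology in the limit.

For (2), let $C$ be a rational curve and $\Sigma\subset C$ a large finite set, with preimage $\Sigma'\subset\PP^1$. Applying (1) to the closures of graphs, we get
$$\bH(f^{-1}C,f^{-1}\Sigma)=\bH(S,S_{\Sigma'})=\bH(\PP^1,\Sigma')=\bH(C,\Sigma).$$
As the fibers are null, $\bH(f^{-1}C)=\bH(C)$.

We next note that such isomorphisms pass to families. Consider a morphism of projective families over a variety $B$, and form the spaces $Q_d$ fiberwise. They are proper over $B$. The direct images of $\Lambda$ are constructible for algebraic stratifications, by descent from the projective varieties $P_d/\C^*$ and their fiber products over $Q_d$. Suppose that the morphism induces an isomorphism on $\bH$ of each fiber. Then the cones $\mathcal K_d$ of the maps between the direct images form an inverse system whose stalks are pro-zero. For fixed $d$, the sets where $\mathcal K_{d'}\to\mathcal K_d$ is nonzero on cohomology are constructible and decreasing in $d'$, with empty intersection. Since $\C$ is uncountable, one of them is empty. So the total spaces have the same Borel--Moore homology in the limit. The same argument applies to pairs of such spaces.

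Now let $Z\subset W$ be closed. Filter $Q_d(Z)$ and $Q_d(f^{-1}Z)$ by the closed sets of maps whose image in $Z$ is a point or a curve of degree at most $e$. For $e=0$ we get the maps into fibers, and the previous paragraph applies with $B=Z$. In particular this treats the maps into fibers over a rational curve. For $e>0$, let $B$ be the locus of irreducible rational curves of degree $e$ in the Chow variety of $Z$. The two strata of index $e$ map continuously to $B$. Their fibers over $C$ are $Q_d(C)$ and $Q_d(f^{-1}C)$ with the maps into fibers removed. So the previous paragraph applies to these pairs. We conclude by the five lemma and induction on $e$.
\end{proof}

\begin{prop}\label{p-fiber}
The following morphisms of projective varieties are equivalences:
\begin{enumerate}
\item[(A)] resolutions of $\Q$-factorial klt varieties;
\item[(B)] contractions of Fano type.
\end{enumerate}
Moreover, the fibers of $\pi:Y\to X$ are null.
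\end{prop}

\begin{proof}
By Proposition \ref{p-rc} and Lemma \ref{l-formal}, the blow up of a smooth variety along a smooth center is an equivalence. So is a bijective morphism, so we may pass to Stein factorizations. A birational morphism $f$ of smooth varieties is dominated by a sequence of such blow ups, so it is surjective on $\bH$ over every closed set. The dominating morphism is surjective for the same reason. Hence $f$ is an equivalence, and in (A) we may choose the resolution. We argue by induction on the dimension $n$ of the source.

\emph{(B) in dimension $n-1$ implies (A) in dimension $n$.} Let $V$ be $\Q$-factorial and klt. Take a log resolution with reduced exceptional divisor $F$, and run a $(K+F)$-MMP with scaling over $V$. It ends with $V$ by \cite{BCHM10}. It suffices to show that in each step $V_i\to Z\leftarrow V_{i+1}$ both morphisms are equivalences.

Since $V$ is $\Q$-factorial, $F$ supports an effective divisor which is anti-ample over $V$, on each of the models. So the exceptional locus of $V_i\to Z$ lies in a component $S$ of $F$. By adjunction $S$ is of Fano type over $Z$. In the case of a flip, the exceptional locus of $V_{i+1}\to Z$ likewise lies in a component $S'$. On $V_i$, lower the other coefficients of $F$ slightly and add a general ample divisor. This gives a plt pair which contains $S'$ and is numerically trivial over $Z$. It stays plt on $V_{i+1}$. As $S'$ maps birationally to its image in $Z$, it is of Fano type over $Z$ too. We conclude by (B) and Lemma \ref{l-formal}(1).

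\emph{(B) in dimension $n$.} Let $f:V\to W$ be a contraction of Fano type. A small $\Q$-factorialization of $V$ is of Fano type over both $V$ and $W$. So we may assume that $V$ is $\Q$-factorial. If $W$ is a point or $\PP^1$, then $V$ is rationally connected \cite{Zhang06,GHS03}, and hence null by (A) and Proposition \ref{p-rc}. By the proof of Lemma \ref{l-formal}(2), it remains to show that $\bH(f^{-1}C)=\bH(C)$ when $C\subsetneq W$ is a point or a rational curve. We treat points first, and then curves.

We use the relative form of a Koll\'ar component (cf.\ \cite[Lemma 1]{Xu14}). Work over a neighborhood of the generic point of $C$. Adding pullbacks of divisors through $C$ to a log Fano boundary and breaking ties, we find a log canonical pair $(V,B)$, numerically trivial over $W$, whose unique log canonical place $S$ has image $C$. Extract $S$ and run a $(-S)$-MMP over $W$. This does not contract $S$. It ends with a $\Q$-factorial model $V'$ of Fano type on which $-S$ is nef. As fibers are connected, $S$ is the full preimage of $C$ in $V'$.

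The crepant boundary on $V'$ is plt. Add a pullback from $W$ to a log Fano boundary on $V'$, so that $S$ has coefficient one. A suitable convex combination of these two boundaries is plt, with anti-ample log canonical divisor. Hence $S\to C$ is of Fano type. Extend $V'$ to a projective $\Q$-factorial klt variety over $W$, by resolving a closure and running an MMP over that closure. By (A), applied to a common resolution, $V$ and $V'$ have the same groups $\bH$ over every closed subset of $W$.

If $C$ is a point, $S$ is null by induction. So the fibers of $V$ and $V'$ over $W$ are null. If $C$ is a curve, extend $S$ to a variety of Fano type over the normalization $\PP^1$. To do so, take a minimal model of a klt boundary which is big and log Calabi--Yau on the generic fiber, and then the ample model of a small perturbation which is ample on that fiber. By induction this extension is an equivalence onto $\PP^1$, so it is null and has null fibers. The first paragraph of the proof of Lemma \ref{l-formal}(2) now gives $\bH(f^{-1}C)=\bH(C)$. This proves (B).

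To show that a fiber is null, we only used that $f$ is of Fano type near that fiber. So the argument applies to the small $\Q$-factorialization of $X$, after a compactification as above. By (A), the fibers of $\pi$ are null.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-main}]
Let $z$ be a cycle in $U$ of dimension $k$, where $1\le k\le c$. By Lemma \ref{l-extend}, it suffices to show that $z$ bounds in $T$.

Embed $Y$ in $X\times\PP^N$, and let $\hat Y\subset X\times\C^{N+1}$ be the relative affine cone. It is smooth away from $X\times0$. To a point $y\in Y$ with homogeneous coordinates $\hat y$, attach the polynomial map
$$\kappa(y):\ t\mapsto\Big(\pi(y),\ \frac{\sum_i\overline{\hat y_i}\,t^i}{|\hat y|^2}\ \hat y\Big)\in\hat Y.$$
It does not depend on the choice of $\hat y$, it is continuous in $y$, and it does not map into $X\times0$.

The space $\pi^{-1}(X_\epsilon)$ retracts to $\pi^{-1}(p)$, so $z$ is homologous in it to a cycle $z'$ on $\pi^{-1}(p)$. Then $\kappa(z')$ is a cycle in $P(\pi^{-1}(p))$, and it bounds there by Proposition \ref{p-fiber}. So $\kappa(z)$ bounds a chain $\xi$ of maps lying over $X_\epsilon$. For some $d$, this chain lies in the variety $\mathcal P$ of polynomial maps $\C\to\hat Y$ of degree at most $d$ which do not map into $X\times0$.

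Finally we move $\xi$ off the singular locus. Define $e(a,\cdot)$ by vector fields on $\hat Y$ which span its tangent bundle away from $X\times0$. Let $a$ range over small polynomials of degree at most $l$. For fixed $u\in\mathcal P$, the set of $a$ such that $e(a,u)|_D$ lies over $\Sing X$ has codimension at least $l+1$, as we see by evaluating at $l+1$ general points of $D$. So if $l\ge\dim\mathcal P$, a general small $a$ avoids these sets for all $u$ in the support of $\xi$.

The projection of $e(a,\xi)$ to $X$ is then a chain in $T$. Scaling $a$ to zero gives a homotopy in $T$ from its boundary to the cycle $z$ of constant maps. Thus $z$ bounds in $T$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{Braun21} L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. 226 (2021).
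\bibitem{Brumfiel87} G. Brumfiel, Quotient spaces for semialgebraic equivalence relations, Math. Z. 195 (1987).
\bibitem{CT26} J.-C. Chen, H.-H. Tseng, Rational curves on Campana orbifolds, arXiv:2611.15191.
\bibitem{dFKX17} T. de Fernex, J. Koll\'ar, C. Xu, The dual complex of singularities, Adv. Stud. Pure Math. 74 (2017).
\bibitem{Drinfeld02} V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.
\bibitem{DGX26} Y.-H. Du, B. Guo, S.-Y. Xie, Algebraic approximation and Oka maps for rationally connected fibrations, arXiv:2609.11883.
\bibitem{EMY03} L. Ein, M. Musta\c t\u a, T. Yasuda, Jet schemes, log discrepancies and inversion of adjunction, Invent. Math. 153 (2003).
\bibitem{Forstneric17} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.
\bibitem{Gaitsgory13} D. Gaitsgory, Contractibility of the space of rational maps, Invent. Math. 191 (2013).
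\bibitem{GNT19} Y. Gongyo, Y. Nakamura, H. Tanaka, Rational points on log Fano threefolds over a finite field, J. Eur. Math. Soc. 21 (2019).
\bibitem{Gournay12} A. Gournay, A Runge approximation theorem for pseudo-holomorphic maps, Geom. Funct. Anal. 22 (2012).
\bibitem{GHS03} T. Graber, J. Harris, J. Starr, Families of rationally connected varieties, J. Amer. Math. Soc. 16 (2003).
\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2), North-Holland, 1968.
\bibitem{Hamm71} H. Hamm, Lokale topologische Eigenschaften komplexer R\"aume, Math. Ann. 191 (1971).
\bibitem{HW26} W. Hu, P. Wu, One-cycles on rationally connected varieties, arXiv:2612.01264.
\bibitem{KS90} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{Kollar93} J. Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties, Invent. Math. 113 (1993).
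\bibitem{Kollar96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Landi26} A. Landi, Minimal log discrepancies are lower semicontinuous and bounded, arXiv:2611.30971.
\bibitem{Larsen73} M. Larsen, On the topology of complex projective manifolds, Invent. Math. 19 (1973).
\bibitem{McLean16} M. McLean, Reeb orbits and the minimal discrepancy of an isolated singularity, Invent. Math. 204 (2016).
\bibitem{Milnor68} J. Milnor, \emph{Singular points of complex hypersurfaces}, Princeton Univ. Press, 1968.
\bibitem{Mumford61} D. Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, Publ. Math. IH\'ES 9 (1961).
\bibitem{Stab26} \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.
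\bibitem{Takayama03} S. Takayama, Local simple connectedness of resolutions of log-terminal singularities, Internat. J. Math. 14 (2003).
\bibitem{Verdier76} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, Invent. Math. 36 (1976).
\bibitem{Wis90} J. Wi\'sniewski, On a conjecture of Mukai, Manuscripta Math. 68 (1990).
\bibitem{Xu14} C. Xu, Finiteness of algebraic fundamental groups, Compos. Math. 150 (2014).
\bibitem{ZXu26} Z. Xu, Free rational curves on singular Fano varieties, arXiv:2611.30137.
\bibitem{Zhang06} Q. Zhang, Rational connectedness of log $\Q$-Fano varieties, J. Reine Angew. Math. 590 (2006).
\end{thebibliography}

\end{document}
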